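\documentclass[11pt]{article}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\oM}{\overline M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bp}{\mathbf p}
\newcommand{\mm}{\mathbf m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
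\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\title{\textbf{Sharp Partial Regularity for Area-Minimizing Currents\\ with an Obstacle in Arbitrary Codimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be an $n$-dimensional integral current, of any codimension, that
minimizes area outside a smooth obstacle. We prove that if the sum of any $n$
principal curvatures of the obstacle is positive, then the interior singular
set and the free boundary of $T$ are countably $(n-1)$-rectifiable, and the
regular part of $T$ is of class $C^{1,1}$. For an arbitrary smooth obstacle,
$T$ detaches at most quadratically at every contact point and has second-order
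contact outside a countably $(n-1)$-rectifiable set. The results hold in
Riemannian manifolds with boundary. Examples show that the dimension $n-1$ is
attained, and that for a smooth obstacle which is only convex the singular set
can have positive $n$-dimensional measure.
\end{abstract}

\section{Introduction and main results}

Let $\oM\subset\R^m$ be a smooth properly embedded submanifold with boundary
$\Gamma$, and let $2\le n<\dim\oM$. The model case is
\[
 \oM=\R^m\setminus\operatorname{int}K,\qquad \Gamma=\partial K,
\]
where the obstacle $K$ is the closure of a smooth domain. Our results are
local, so by Nash's theorem they apply in every smooth Riemannian manifold with
boundary. For currents and varifolds we follow \cite{Simon}.

\begin{definition}
Let $U\subset\R^m$ be open. An integer rectifiable $n$-current $T$ in $U$, with
$\partial T=0$ and $\spt T\subset\oM$, is a \emph{constrained minimizer} if
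\[
 \|T\|(W)\le\|T+\partial S\|(W)
\]
whenever $W\Subset U$ is open and $S$ is an integral $(n+1)$-current with compact
support in $W\cap\oM$.
\end{definition}

The \emph{contact set} and the \emph{free boundary} are
\[
 \cC:=\spt T\cap\Gamma,\qquad
 \cF:=\cC\cap\overline{\spt T\setminus\Gamma}.
\]
A point of $\spt T$ belongs to $\Reg(T)$ if, near it, $T$ is an integer multiple
of an oriented embedded $C^1$ submanifold. We put
$\Sing(T):=\spt T\setminus\Reg(T)$. A set is \emph{countably $k$-rectifiable} if
$\cH^k$-almost all of it is covered by countably many Lipschitz images of $\R^k$.

Let $\rho$ be the intrinsic distance from $\Gamma$ in $\oM$. We call $\Gamma$
\emph{strictly $n$-concave} if
\begin{equation}\label{eq:concave}
 \tr_\pi\Hess\rho(x)>0
 \qquad\text{for all }x\in\Gamma\text{ and all $n$-planes }\pi\subset T_x\Gamma.
\end{equation}
In the model case this holds for every uniformly convex $K$. For $n=m-1$ it says
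that $K$ has positive mean curvature. It corresponds to the usual assumption of
the scalar theory that the obstacle is strictly superharmonic.

The Plateau problem with an obstacle is well understood for hypersurfaces.
Regularity of minimizing boundaries near the obstacle goes back to Miranda
\cite{Miranda} and was developed in \cite{BarozziMassari,Lin,SWZ}. The optimal
class is $C^{1,1}$, as for graphs \cite{BrezisKinderlehrer}. Once the surface is
a graph, its free boundary is described by Caffarelli's theory
\cite{Caffarelli77,Caffarelli98}; see also Weiss \cite{Weiss} and
Focardi--Geraci--Spadaro \cite{FGS}. Parametrized surfaces with obstacles were
studied by Tomi \cite{Tomi} and Hildebrandt \cite{Hildebrandt}. Their work
continues in the theory of constraint maps \cite{FKS,FGKS,Liu}.

In higher codimension, minimizing currents have branch points. Without an
obstacle, Almgren \cite{Almgren} proved that the interior singular set has
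dimension at most $n-2$. De Lellis--Spadaro \cite{DS3} gave a new proof, and
Spolaor \cite{Spolaor} extended the bound to semicalibrated currents. For
stationary integral varifolds, the bound $n-1$ is announced in the recent
preprint \cite{OpenAI}.

None of these results applies along $\cF$, where the mean curvature of a
constrained minimizer jumps and its sheets can separate after coinciding on an
open set. The theorems of Allard \cite{Allard} and Bombieri \cite{Bombieri} give
only that $\Reg(T)$ is dense in $\spt T$. For general almost minimizers nothing
more is true, by the examples of Goering--Skorobogatova \cite{GS}. To our
knowledge, it was not known in higher codimension whether a constrained
minimizer is regular almost everywhere, even when the obstacle is a ball.

The following theorem answers this question with the optimal dimension bound.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be strictly $n$-concave and let $T$ be a constrained minimizer. Then
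the relatively closed sets $\Sing(T)$ and $\cF$ are countably
$(n-1)$-rectifiable. In particular, both have Hausdorff dimension at most $n-1$.
The submanifold $\Reg(T)$ is locally $C^{1,1}$, and it is smooth outside $\cF$.
\end{theorem}

We deduce it from a result that needs no curvature assumption. For $x\in\cC$ set
\[
 \mathbf d(x):=\limsup_{r\downarrow0}\,r^{-2}
 \sup\{\dist(z,\Gamma):z\in\spt T\cap B_r(x)\}.
\]

\begin{theorem}\label{thm:general}
Let $\Gamma$ be smooth and let $T$ be a constrained minimizer. Then $\Reg(T)$ is
locally $C^{1,1}$, the function $\mathbf d$ is locally bounded on $\cC$, and
\[
 \cD:=\{x\in\cC:\mathbf d(x)>0\}
\]
is countably $(n-1)$-rectifiable.
\end{theorem}

The dimension and the regularity class in Theorem~\ref{thm:main} are optimal,
and the inequality in \eqref{eq:concave} has to be strict.

\begin{theorem}\label{thm:sharp}
Let $2\le n<m$.
\begin{enumerate}[label=\textup{(\roman*)}]
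\item There is a smooth convex obstacle in $\R^m$ satisfying \eqref{eq:concave}
that admits a constrained minimizer for which $\Sing(T)=\cF$ is an
$(n-1)$-dimensional disk. It also admits a constrained minimizer without
singular points that is not $C^2$.
\item There is a smooth convex obstacle in $\R^m$ that admits a constrained
minimizer with $\cH^n(\Sing(T)\cap\cF)>0$.
\end{enumerate}
\end{theorem}

We do not prove that $\cF$ has locally finite $\cH^{n-1}$ measure, nor that $T$
splits into $C^{1,1}$ sheets outside a set of dimension $n-2$.

The proof consists of five propositions. Section~\ref{sec:reaction} shows that
$T$ is almost minimizing in the sense of De Lellis--Spadaro--Spolaor \cite{DSS}.
It also shows that the reaction of the obstacle is almost orthogonal to a
parabolic dilation field. Two devices of that section are used for constraint
maps by Liu \cite{Liu}: comparison through retractions with Lipschitz constant
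close to one (see also Luckhaus \cite{Luckhaus}), and the first-order vanishing
of the tangential part of the reaction. Section~\ref{sec:detach} proves the
quadratic upper bound, and Section~\ref{sec:area} relates the density ratio to
the height over a plane.

Contact points are then divided according to the decay of the height, as in the
planar frequency method of Krummel--Wickramasekera \cite{KW1,KW3}; compare
\cite{DSk,KMW}. Section~\ref{sec:slow} bounds the dimension of the points of slow
decay by $n-2$. At the other points, Section~\ref{sec:weiss} proves a
monotonicity formula of Weiss type \cite{Weiss} for the whole current. This
controls Jones' square function, following the strategy of Naber--Valtorta
\cite{NV}. No center manifold is needed along $\cF$, because the obstacle is
already visible at second order. Section~\ref{sec:sharp} contains the examples.

\section{Almost minimality and the reaction}\label{sec:reaction}

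Fix $x_0\in\cC$. After shrinking $U$ and modifying $\oM$ away from $x_0$, we may
assume that $\oM$ is compact. Extend it across $\Gamma$ to a smooth submanifold
$\Sigma$ without boundary. Near $x_0$ take Fermi coordinates
$(q^1,\dots,q^{\dim\Gamma},\rho)$ for $\Gamma$ in $\Sigma$, and put
\[
 t:=\rho+\kappa\rho^2.
\]
Here $\kappa\ge0$ is fixed so that $2\kappa$ exceeds all eigenvalues of
$\Hess\rho$ on $\Gamma$. On $\oM$, near $x_0$, the function $t$ is comparable to
$\dist(\cdot,\Gamma)$.

Extend $q^a$ and $t$ by composing with the nearest-point projection $\Pi$ onto
$\Sigma$. Let $\sigma_j(z)$ be the components of $z-\Pi(z)$ in an orthonormal
normal frame; they are absent in the model case. Then $(q,t,\sigma)$ is a smooth
chart of $\R^m$. Along $\Sigma$, the three families $\{Dq^a\}$, $\{Dt\}$ and
$\{D\sigma_j\}$ are mutually orthogonal, and $D^2t=\Hess t$ on $T\Sigma$.

Write $\mu:=\|T\|$. Let $T_z$ be the approximate tangent plane at $z$, let
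$\nabla$ be the gradient along $T_z$, and let $X^\perp$ be the component of $X$
normal to $T_z$. Set
\[
 f(z):=\tr_{T_z}D^2t(z).
\]
An integral current $T_0$ with compact support is \emph{$\Omega$-minimal}
\cite[Definition~1.1]{DSS} if
\[
 \M(T_0)\le\M(T_0+\partial S)+\Omega\,\M(S)
\]
for every compactly supported integral $(n+1)$-current $S$ in $\R^m$. This
property passes to restrictions that are integral currents. Dilation by $1/r$
replaces $\Omega$ by $\Omega r$.

\begin{proposition}\label{prop:reaction}
There are $\Lambda,C\ge1$ and arbitrarily small balls $B=B_R(x_0)$ with the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The current $T_0:=T\res B$ is $\Lambda$-minimal.
\item There is a vector field $H$ with $|H|\le\Lambda$ such that
\begin{equation}\label{eq:firstvar}
 \int\dv_{T_z}X\dd\mu=-\int H\cdot X\dd\mu\qquad(X\in C^1_c(B;\R^m)).
\end{equation}
Moreover, $\mu$-almost everywhere in $B$,
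\begin{equation}\label{eq:H}
 H=-\eta\,Dt+\sum_j\eta_jD\sigma_j,\qquad
 0\le\eta\le\Lambda,\qquad|\eta_j|\le\Lambda,\qquad\eta\,t=0.
\end{equation}
\item Place the origin at a point of $\cC\cap B$. Then
\begin{equation}\label{eq:Hz}
 |H\cdot z|\le C|z|^2\qquad\mu\text{-a.e. in }B.
\end{equation}
If $\pi\subset T_0\Gamma$ is an $n$-plane and $y$ is the projection of $z$ onto
$\pi^\perp$, then
\begin{equation}\label{eq:cancel}
 |H\cdot(z+y)|+|Dt\cdot(z+y)-2t|\le C\bigl(|z||y|+|z|^3\bigr)
 \qquad\mu\text{-a.e. in }B.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: retraction through thin layers.}
The compact set $\oM$ has reach at least $4\delta_0$ for some $\delta_0>0$
\cite[Theorem~4.18]{Federer}. Let $d:=\dist(\cdot,\oM)$ and $A_s:=\{d\le s\}$.
For $0\le s\le s'\le\delta_0$, the nearest-point projection $\cR_s$ onto $A_s$ is
defined on $A_{s'}$, and
\begin{equation}\label{eq:retract}
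 \Lip(\cR_s|_{A_{s'}})^n\le1+C(s'-s)
\end{equation}
by \cite[Theorem~4.8(8) and Corollary~4.9]{Federer}. It moves points of $A_{s'}$
by at most $s'-s$ and sends $\{s\le d\le s'\}$ into $\{d=s\}$.

Choose $R<\delta_0/2$ such that $B_{4R}(x_0)\Subset U$, the chart is defined near
$\overline B$, and $T_0$ is integral. Let $S$ be given. Projection onto
$\overline B$ fixes $T_0$ and does not increase mass, so we may assume that
$\spt S\subset\overline B$. Put $T':=T_0+\partial S$ and $\delta:=R/k$, where $k$ is
a positive integer.

By slicing, for $1\le j\le k+1$ there is $s_j\in((j-1)\delta,j\delta)$ such that
$S\res\{d<s_j\}$ is integral and
\[
 Y_j:=\partial(S\res\{d<s_j\})-(\partial S)\res\{d<s_j\}
\]
is supported in $\{d=s_j\}$, with $\sum_j\delta\,\M(Y_j)\le\M(S)$. Since
$d\le R$ on $\overline B$, we have $Y_{k+1}=0$.

Call a rectifiable current $Y$ supported in $\{d=s_j\}$ \emph{$j$-admissible} if
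\[
 T'\res\{d<s_j\}+Y=T_0+\partial Z
\]
for an integral current $Z$ supported in $A_{s_j}\cap\overline B_{3R-s_j}(x_0)$.
Let $m_j$ be the infimum of $\M(Y)$ over these $Y$. The slice $Y_j$ is
$j$-admissible, so $m_j\le\M(Y_j)$. If $Y$ is $(j+1)$-admissible, then
\[
 (\cR_{s_j})_\#\bigl(T'\res\{s_j\le d<s_{j+1}\}+Y\bigr)
\]
is $j$-admissible. Hence \eqref{eq:retract} gives
\begin{align*}
 m_j&\le(1+C\delta)\bigl(m_{j+1}+\|T'\|(\{s_j\le d<s_{j+1}\})\bigr)\\
 &\le m_{j+1}+C\delta\,\M(Y_{j+1})+(1+C\delta)\|T'\|(\{s_j\le d<s_{j+1}\}).
\end{align*}
Summing over $j$, we obtain
\[
 m_1\le C\M(S)+(1+C\delta)\|T'\|(\{d\ge s_1\}).
\]
If $Y$ is $1$-admissible, then $(\cR_0)_\#Z$ is supported in
$\oM\cap\overline B_{3R}(x_0)$. The minimality of $T$ therefore implies
\[
 \M(T_0)\le(1+C\delta)\bigl(\|T'\|(\{d<s_1\})+m_1\bigr).
\]
Letting $k\to\infty$ proves (i), with $\Lambda$ depending only on $n$ and $\delta_0$.

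\medskip\noindent\emph{Step 2: the first variation.}
Let $\Phi_s$ be the flow of $X\in C_c^\infty(B;\R^m)$. The homotopy formula gives
$(\Phi_s)_\#T_0-T_0=\partial S$ with $\M(S)\le|s|\int|X|\dd\mu+o(s)$. By (i),
\[
 \Bigl|\int\dv_{T_z}X\dd\mu\Bigr|\le\Lambda\int|X|\dd\mu,
\]
which yields \eqref{eq:firstvar}. If $0\le\varphi\in C_c^\infty(B)$, the forward
flows of $\pm\varphi Dq^a$, $\varphi Dt$ and $\pm\varphi\,tDt$ map $\oM$ into
itself. Their first variations are thus nonnegative. Consequently
\[
 H\cdot Dq^a=0,\qquad H\cdot Dt\le0,\qquad t\,H\cdot Dt=0
 \qquad\mu\text{-a.e.}
\]
Since $|Dt|=1$ on $\Gamma$, this is \eqref{eq:H}.

\medskip\noindent\emph{Step 3: the two cancellations.}
Let $F$ be one of the functions $t,\sigma_j$. Since $F(0)=0$, Taylor's formula gives
\[
 DF(z)\cdot z=F(z)+O(|z|^2).
\]
If $\pi\subset T_0\Gamma$, then $DF(0)\cdot y=DF(0)\cdot z$. Therefore
\begin{align*}
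 DF(z)\cdot(z+y)
 &=2DF(0)\cdot z+D^2F(0)(z,z)+O(|z||y|+|z|^3)\\
 &=2F(z)+O(|z||y|+|z|^3).
\end{align*}
In \eqref{eq:H}, each gradient $DF$ occurs only at points where $F=0$. This proves
(iii).
\end{proof}

\section{Quadratic detachment}\label{sec:detach}

Fix $B$ as above, with $\Lambda R\le1$. We use the following consequences of the
monotonicity formula \cite[\S17]{Simon}. The density $\Theta(x)\ge1$ exists on
$\spt T\cap B$. For $x\in\spt T\cap B_{3R/4}(x_0)$ and $r\le R/4$,
\begin{equation}\label{eq:ahlfors}
 cr^n\le\mu(B_r(x))\le Cr^n,\qquad
 \omega_x(r):=\int_{B_r(x)}\frac{|(z-x)^\perp|^2}{|z-x|^{n+2}}\dd\mu(z)\le C.
\end{equation}
In particular, $\omega_x(r)\to0$ as $r\downarrow0$.

For $F\in C^2$ put $\Delta F:=\tr_{T_z}D^2F+H\cdot DF$. By \eqref{eq:H},
\[
 \Delta t=f-\eta.
\]
Define the nonnegative weights
\[
 \phi(\tau):=c_n(1-\tau)_+^4,\qquad\psi:=-2\phi',\qquad\chi:=-2\psi',
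\]
where $\int_{\R^n}\phi(|\xi|^2)\dd\xi=1$. Note that $\phi\le\psi$ on $[0,\infty)$.
When a center $x$ is understood, we translate it to the origin and write
\[
 \av F_\psi=\av F_\psi(r):=r^{-n}\int F(z)\,\psi(|z|^2/r^2)\dd\mu(z),
\]
and similarly for $\phi$ and $\chi$. A dot denotes $r\,\mathrm d/\mathrm dr$.
Testing \eqref{eq:firstvar} with $F\psi z$ and with $\phi DF$ gives
\begin{align}
 r\frac{\mathrm d}{\mathrm dr}\av F_\psi
 &=\av{z\cdot\nabla F+F\,H\cdot z}_\psi+r^{-2}\av{F|z^\perp|^2}_\chi,\label{eq:I}\\
 \av{z\cdot\nabla F}_\psi&=r^2\av{\Delta F}_\phi.\label{eq:II}
\end{align}
Identity \eqref{eq:I} also holds with $(\phi,\psi)$ in place of $(\psi,\chi)$.
Finally, set
\[
 \cC':=\cC\cap B_{R/2}(x_0),\qquad
 \mm(x,r):=\sup_{\spt T\cap B_r(x)}t.
\]

\begin{proposition}\label{prop:detach}
There is $C<\infty$ such that
\begin{equation}\label{eq:upper}
 \limsup_{r\downarrow0}r^{-2}\mm(x,r)\le C\qquad(x\in\cC').
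\end{equation}
Moreover, $\Reg(T)\cap B$ is locally $C^{1,1}$.
\end{proposition}

\begin{proof}
\emph{Step 1: mean value inequalities.}
Let $B_r(x)$ be a ball as in \eqref{eq:ahlfors}. Suppose that $F\ge0$ and
$\Delta F\ge-r^{-2}F$ hold $\mu$-almost everywhere in it. By \eqref{eq:I} and
\eqref{eq:II},
\[
 s\frac{\mathrm d}{\mathrm ds}\av F_\psi(s)
 \ge-\Bigl(\frac{s^2}{r^2}+\Lambda s\Bigr)\av F_\psi(s)\qquad(0<s<r).
\]
Integration gives $F(x)\le Cr^{-n}\int_{B_r(x)}F\dd\mu$.

We apply this to $F=t+\|\Delta t\|_\infty r^2$. We also apply it to
$F=|y|^2+\Lambda^2r^4$, where $y(z)$ is the component of $z$ normal to a fixed
affine $n$-plane; here $\Delta|y|^2=2|\nabla y|^2+2H\cdot y\ge-2\Lambda|y|$.
The results are
\begin{equation}\label{eq:mean}
 t(x)\le Cr^{-n}\int_{B_r(x)}t\dd\mu+Cr^2,\qquad
 |y(x)|^2\le Cr^{-n}\int_{B_r(x)}|y|^2\dd\mu+Cr^4.
\end{equation}

\medskip\noindent\emph{Step 2: the upper bound.}
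Let $x=0\in\cC'$. Using \eqref{eq:mean} on balls of radius $\theta r$ centered in
$\spt T\cap B_{r/4}$, we get
\begin{equation}\label{eq:sup}
 \mm(0,r/4)\le C\theta^{-n}\av t_\psi(r)+C\theta^2r^2
 \qquad(0<\theta\le\tfrac14).
\end{equation}
Next integrate \eqref{eq:I} for $F=t$ from $0$ to $r$. Since $t(0)=0$ and
$\Delta t\le f$, identity \eqref{eq:II}, estimate \eqref{eq:Hz} and Fubini's
theorem give
\begin{equation}\label{eq:average}
 \av t_\psi(r)\le\int_0^rs\,\av f_\phi(s)\dd s+Cr^3+C\omega_0(r)\,\mm(0,r).
\end{equation}
Combine these estimates with $\theta=1/4$. Because $\omega_0(r)\to0$, the quotient
$g(r):=r^{-2}\mm(0,r)$ satisfies $g(r/4)\le C+\frac12g(r)$ for small $r$, with $C$
independent of the point. Iteration proves \eqref{eq:upper}.

\medskip\noindent\emph{Step 3: regular points.}
Off $\Gamma$, the set $\Reg(T)$ is a smooth minimal submanifold of $\Sigma$. Let
$x\in\Reg(T)\cap\Gamma$. Since $H$ is bounded, Allard's theorem and the $L^p$
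theory for the minimal surface system show that $\spt T$ is near $x$ a graph of
class $W^{2,p}$ for every $p<\infty$. Its tangent plane at $x$ lies in
$T_x\Gamma$, so after relabeling we may use $q^1,\dots,q^n$ as coordinates on it.

By \eqref{eq:H}, the functions $\Delta q^a=\tr_{T_z}D^2q^a$ are H\"older
continuous. So are $f$ and the coefficients of the Laplace--Beltrami operator
\[
 \Delta=g^{ij}\partial_{ij}+(\Delta q^i)\partial_i.
\]
Schauder theory shows that all $q^a$ are $C^2$ functions of $q^1,\dots,q^n$.
The remaining coordinate satisfies $t\ge0$, $|\Delta t|\le C$, and $\Delta t=f$
in $\{t>0\}$. Harnack's inequality gives $t\le C\dist(\cdot,\{t=0\})^2$ near $x$.
Interior Schauder estimates, on balls whose radius is half this distance, then
bound $\partial_{ij}t$ in $\{t>0\}$. On $\{t=0\}$ these derivatives vanish almost
everywhere. Thus $t\in C^{1,1}$ near $x$.
\end{proof}

\section{Comparison of area and height}\label{sec:area}

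By Proposition~\ref{prop:reaction}(i) and the usual compactness argument
\cite[\S\S34--35]{Simon}, every blow-up sequence of $T$ has a subsequence that
converges, together with its mass measures, to an area-minimizing cone. The
\emph{spine} of such a cone is the linear space of points where the density
equals that at the vertex. If the spine has dimension at least $n-1$, the cone
is an integer multiple of a plane. By Almgren's stratification theorem
\cite{White}, the points at which every tangent cone has a spine of dimension at
most $n-2$ form a set of dimension at most $n-2$. Therefore
\begin{equation}\label{eq:strata}
 \dim_{\cH}\Bigl(\cC'\setminus\bigcup_{Q=1}^\infty\cC_Q\Bigr)\le n-2,
 \qquad\cC_Q:=\{x\in\cC':\Theta(x)=Q\}.
\end{equation}

Given an $n$-plane $\pi$, let $\bp$ be the projection onto it. Put $y:=z-\bp z$,
$D_s:=B_s\cap\pi$ and $\bC_s:=\bp^{-1}(D_s)$. For multiple-valued maps, their
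distance $\mathcal G$ and Dir-minimizers, see \cite{DSQ}.

We need two results of De Lellis--Spadaro--Spolaor, both valid in every dimension.
Let $T_1$ be $\Omega$-minimal, without boundary in $\bC_4$, and let
$\bp_\#(T_1\res\bC_4)=q\cur{D_4}$ with $q\ge1$. Set
$E:=\|T_1\|(\bC_4)/|D_4|-q$. There are $\varepsilon,\beta,C>0$, depending only on
$n,m,q$, such that the following statements hold if $E<\varepsilon$.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item \cite[Theorem~1.4]{DSS} There is a $q$-valued map $v$ on $D_1$ with
$\Lip v\le CE^\beta$, whose graph agrees with $T_1$ over a closed set $G$, and
\[
 |D_1\setminus G|+\Bigl|\|T_1\|(\bC_1)-q|D_1|-\frac12\int_{D_1}|Dv|^2\Bigr|
 \le CE^\beta(E+\Omega^2).
\]
\item \cite[Theorems~2.1 and~3.1]{DSS} There is a $q$-valued map $\tilde v$ on
$D_3$ with $\Lip\tilde v\le CE^{1/(4n)}$, whose graph agrees with $T_1$ over a set
$\tilde G$, and
\[
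 |D_3\setminus\tilde G|+\|T_1\|\bigl(\bp^{-1}(D_3\setminus\tilde G)\bigr)
 \le CE^{1-1/(2n)}.
\]
In particular, $\int_{D_3}|D\tilde v|^2\le CE$. Given $\delta>0$, if $E$ and
$\Omega E^{-1/2}$ are small enough, there is a Dir-minimizing $w$ on $D_2$ with
\[
 \int_{D_2}\Bigl(\mathcal G(\tilde v,w)^2+(|D\tilde v|-|Dw|)^2\Bigr)\le\delta E.
\]
\end{enumerate}

Set $L:=32$ and $r_0:=R/(4L)$. For $x\in\cC_Q$, translated to the origin, define
\begin{align*}
 a&:=\av1_\phi-Q,& h&:=r^{-2}\av{|y|^2}_\psi,\\
 b&:=-r^{-2}\av{y\cdot z^\perp}_\psi,& p&:=r^{-2}\av{|z^\perp|^2}_\psi.
\end{align*}
Then $a\to0$ as $r\downarrow0$, and $b^2\le ph$. We write $a(x,r)$ and $h(x,r,\pi)$
when the arguments matter, and put
\[
 \cE:=h(x,Lr,\pi)+r^2,\qquad h_*(x,r):=\min_\pi h(x,r,\pi).
\]

\begin{proposition}\label{prop:area}
There are $\beta\in(0,1]$ and $C<\infty$ such that the following hold for all
$x\in\cC_Q$, all $r\le r_0$ and all $n$-planes $\pi,\pi'$.
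\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\bp'$ is the projection onto $\pi'$, then
\begin{gather}
 r^{-2}\sup_{\spt T\cap B_{8r}}|y|^2+r^{-n}\int_{B_{7r}}|\nabla y|^2\dd\mu\le C\cE,
 \label{eq:height}\\
 \|\bp-\bp'\|^2\le C\bigl(h(x,r,\pi)+h(x,r,\pi')\bigr).\label{eq:planes}
\end{gather}
\item One has
\begin{equation}\label{eq:system}
 \dot a=p+\av{H\cdot z}_\phi,\qquad
 \dot h=2b+e_1,\qquad
 b=2a+\av{H\cdot y}_\phi+e_2,
\end{equation}
where
\begin{equation}\label{eq:errors}
 |e_1|+|e_2|\le C\cE^{1+\beta}\qquad\text{whenever }|a|\le\tfrac14.
\end{equation}
For fixed $x$, the errors $e_1,e_2$ tend to zero as $r\downarrow0$, uniformly in $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: height, tilt and choice of plane.}
The height bound in \eqref{eq:height} follows from \eqref{eq:mean} on balls of
radius $8r$. The tilt bound follows by testing \eqref{eq:firstvar} with $\zeta^2y$,
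where $\zeta$ is a cutoff between $B_{7r}$ and $B_{8r}$.

Let $\theta:=\|\bp-\bp'\|\le1$. There are unit vectors $e\in\pi$ and $e'\perp\pi'$
with $\bp e'=\theta e$. Put $V:=\pi\cap e^\perp$ and $y':=z-\bp'z$. Then
$\theta|z\cdot e|\le|y|+|y'|$, and hence
\[
 \theta^2\dist(z,V)^2\le3\bigl(|y|^2+|y'|^2\bigr).
\]
By \eqref{eq:ahlfors}, the $\epsilon r$-neighborhood of the $(n-1)$-plane $V$ has
mass at most $C\epsilon r^n$ in $B_{r/2}$. Thus
$\int_{B_{r/2}}\dist(z,V)^2\dd\mu\ge cr^{n+2}$, and \eqref{eq:planes} follows.

\medskip\noindent\emph{Step 2: the identities.}
The formula for $\dot a$ is \eqref{eq:I} with $F=1$ and weight $\phi$. Since
$z\cdot\nabla|y|^2=2|y|^2-2y\cdot z^\perp$, the other two formulas are
\eqref{eq:I} and \eqref{eq:II} for $F=|y|^2$, with
\[
 e_1=r^{-2}\av{|y|^2H\cdot z}_\psi+r^{-4}\av{|y|^2|z^\perp|^2}_\chi,
 \qquad e_2=\av{|\nabla y|^2}_\phi-h-2a.
\]
We have $|e_1|\le Cr^2+C\omega_x(r)$ and $b^2\le C\omega_x(r)$. So $e_1$ and
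$e_2=b-2a-\av{H\cdot y}_\phi$ tend to zero, uniformly in $\pi$. Moreover,
$|z^\perp|\le|y|+C|z||\nabla y|$, so \eqref{eq:Hz} and \eqref{eq:height} give
$|e_1|\le C\cE^2$. As $e_2$ and $\cE$ are uniformly bounded, it remains to estimate
$e_2$ when $\cE$ is small.

\medskip\noindent\emph{Step 3: the oriented excess.}
Rescale so that $r=1$; the current is now $\Omega$-minimal with
$\Omega\le\Lambda\cE^{1/2}$. Let $T_1$ be its restriction to a ball $B_s$, where
$s\in(7,8)$ is chosen so that $T_1$ is integral. For small $\cE$, estimate
\eqref{eq:height} gives $|y|\le1$ on $\spt T_1$. Thus $T_1$ has no boundary in
$\bC_6$. By the constancy theorem, $\bp_\#(T_1\res\bC_6)=q\cur{D_6}$. We orient
$\pi$ so that $q\ge0$; by \eqref{eq:ahlfors}, $q\le C$.

We flatten $T_1$ as in Hardt--Simon \cite{HardtSimon}. Take $\zeta\in C_c^\infty(D_5)$
with $0\le\zeta\le1$ and $\zeta=1$ on $D_4$, and let $\Phi(z):=z-\zeta(\bp z)y$.
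Then $\Phi_\#T_1-T_1=\partial S$ with $\M(S)\le C\cE^{1/2}$, and
$\Phi_\#(T_1\res\bC_4)=q\cur{D_4}$. For a unit vector $\tau\in T_z$,
\[
 |D\Phi\,\tau|^2\le1+C\bigl(|y|^2+|\nabla y|^2\bigr).
\]
The area formula, \eqref{eq:height} and $\Omega$-minimality therefore give
\begin{equation}\label{eq:excess}
 E=\frac{\|T_1\|(\bC_4)}{|D_4|}-q\le C\cE.
\end{equation}
In view of the lower mass bound, this forces $q\ge1$.

\medskip\noindent\emph{Step 4: expansion of the area.}
Apply (A1). Since $q$ is bounded, we may use a single $\beta\in(0,1]$. The Taylor
expansion of the area of a graph gives
\[
 \|T_1\|(\bp^{-1}G)\ge q|G|+\frac12\int_G|Dv|^2-C\cE^{1+\beta}.
\]
Subtracting this from the mass estimate in (A1), we find
\[
 \|T_1\|(\bC_1\setminus\bp^{-1}G)\le C\cE^{1+\beta}.
\]
Let $\mathbf j:=\vec T\cdot\vec\pi$ be the signed Jacobian of $\bp$ on $T_z$. Over
$G$ we have $|1-\mathbf j-\frac12|\nabla y|^2|\le C|\nabla y|^4$ and
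$|\nabla y|\le C\cE^\beta$. Hence
\[
 \int_{\bC_1}\Bigl|1-\mathbf j-\frac12|\nabla y|^2\Bigr|\dd\|T_1\|\le C\cE^{1+\beta}.
\]
On the other hand,
\[
 \int\phi(|\bp z|^2)\,\mathbf j\dd\|T_1\|=q,\qquad
 \phi(|\bp z|^2)=\phi(|z|^2)+\tfrac12\psi(|z|^2)|y|^2+O(|y|^4).
\]
Together with \eqref{eq:height}, these formulas yield
\[
 \av1_\phi=q+\tfrac12\av{|\nabla y|^2}_\phi-\tfrac12h+O(\cE^{1+\beta}).
\]
If $|a|\le1/4$ and $\cE$ is small, then $q=Q$, and this is the required bound on $e_2$.
\end{proof}

\section{Contact points of slow decay}\label{sec:slow}

Call $x\in\cC_Q$ \emph{fast} if
\[
 h_*(x,r)=O(r^{2\lambda})\quad\text{as }r\downarrow0,\qquad\text{for every }\lambda<1,
\]
and \emph{slow} otherwise.

\begin{proposition}\label{prop:slow}
The set $\mathcal S$ of slow points of $\cC_Q$ has Hausdorff dimension at most $n-2$.
\end{proposition}

\begin{proof}
\emph{Step 1: differential inequalities for the optimal height.}
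Fix $x\in\mathcal S$ and omit it from the notation. Let $\pi_r$ be a plane realizing
$h_*(r)$. The function $h_*$ is locally Lipschitz, and $h(\cdot,\pi_r)$ touches it
from above at $r$. Thus $\dot h_*(r)=\dot h(r,\pi_r)$ for almost every $r$. Also
\[
 h(r,\pi_r)\le h(r,\pi_{Lr})\le L^{n+2}h_*(Lr),
\]
so \eqref{eq:planes} gives $h(Lr,\pi_r)\le Ch_*(Lr)$.

Put $\gamma:=\beta/2$. Since the errors in \eqref{eq:errors} also tend to zero, they
are bounded by $o(1)\cE^{1+\gamma}$. Furthermore,
$|\av{H\cdot y}_\phi|\le Cr\sqrt h$. Evaluate $b$ on $\pi_r$. For almost every small
$r$ with $h_*(r)>0$, equations \eqref{eq:system} and \eqref{eq:Hz} imply
\begin{equation}\label{eq:ode}
 |\dot h_*-2b|+|b-2a|\le\epsilon(r),\qquad\dot a\ge\frac{b^2}{h_*}-Cr^2,
\end{equation}
where
\[
 \epsilon(r):=\delta(r)\,h_*(Lr)^{1+\gamma}+Cr\sqrt{h_*(r)}+Cr^2.
\]
Here $\delta$ is continuous and nondecreasing, with $\delta(0)=0$.

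\medskip\noindent\emph{Step 2: slow decay persists at all small scales.}
We claim that there are $\lambda<1$ and $r_1>0$ such that
\begin{equation}\label{eq:lower}
 h_*(sr)\ge s^{2\lambda}h_*(r)>0\qquad(0<s\le1,\ 0<r\le r_1).
\end{equation}
Since $x$ is slow, $r^{-2\lambda_0}h_*(r)$ is unbounded for some $\lambda_0\in(0,1)$.
Fix $\lambda_0<\lambda_1<\lambda_2<\lambda<1$. There are arbitrarily small $r_1<r_0/L$ with
\begin{equation}\label{eq:start}
 h_*(r_1)>r_1^{2\lambda_0},\qquad
 h_*(r)\le(r/r_1)^{2\lambda_0}h_*(r_1)\quad(r_1\le r\le r_0).
\end{equation}
Put $I:=2a/h_*$, and consider the open conditions
\begin{equation}\label{eq:boot}
 h_*(r)>r^{2\lambda},\qquad h_*(Lr)<L^2h_*(r),\qquad I(r)<\lambda_2.
\end{equation}
Wherever the first two hold, \eqref{eq:ode} gives
\begin{equation}\label{eq:relative}
 \Bigl|\frac{\dot h_*}{h_*}-2I\Bigr|\le\frac{2\epsilon}{h_*}
 \le C\delta(r)h_*^\gamma+Cr^{1-\lambda}.
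\end{equation}
The right-hand side is small for small $r$, because $h_*$ is bounded.

By \eqref{eq:start}, the first two conditions hold near $r_1$. Average
\eqref{eq:relative} over short intervals to the right of $r_1$ and use
\eqref{eq:start} again. This gives $I(r_1)<\lambda_1$ if $r_1$ is small.

Let $(r_3,r_1]$ be the maximal interval on which \eqref{eq:boot} holds. There
$\dot h_*\le2\lambda h_*$ by \eqref{eq:relative}, so it suffices to show that $r_3=0$.
Suppose that $r_3>0$. Together with \eqref{eq:start}, this differential inequality
shows that $r^{-2\lambda}h_*(r)$ attains its maximum over $[r_3,r_0]$ at $r_3$.
The first two conditions thus hold at $r_3$, and so $I(r_3)=\lambda_2$.

Choose $r_2\in(r_3,r_1)$ such that $I(r_2)=\lambda_1$ and
$\lambda_1\le I\le\lambda_2$ on $[r_3,r_2]$. On this interval
$\dot h_*\ge\lambda_1h_*$, whence
\[
 \int_{r_3}^{r_2}h_*^\gamma\,\frac{\mathrm dr}r
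 \le\frac{h_*(r_2)^\gamma}{\gamma\lambda_1}\le C.
\]
We also have $|b|\le2h_*$ there. By \eqref{eq:ode},
\[
 \dot I\ge\frac{2b^2-2a\,\dot h_*}{h_*^2}-\frac{Cr^2}{h_*}\ge-\frac{C\epsilon}{h_*}.
\]
Integrating and using \eqref{eq:relative}, we obtain
$\lambda_2-\lambda_1\le C\delta(r_1)+Cr_1^{1-\lambda}$, with $C$ independent of
$r_1$. This is false for small $r_1$, and \eqref{eq:lower} follows.

\medskip\noindent\emph{Step 3: blow-up at a density point.}
Suppose that $\cH^d(\mathcal S)>0$ for some $d>n-2$. By \cite[Theorem~3.6]{Simon},
there are $x\in\mathcal S$ and $r_k\downarrow0$ with
\[
 \cH^d_\infty(\mathcal S\cap B_{r_k}(x))\ge cr_k^d.
\]
Take $x=0$, and let $T_k$ be the dilation of $T$ by $1/r_k$. Along a subsequence,
the closures of $r_k^{-1}\mathcal S\cap B_1$ converge in Hausdorff distance to a
compact set $Z$ with $\cH^d(Z)>0$, and $T_k$ converges to an area-minimizing cone.
By upper semicontinuity of the density, $Z$ lies in the spine. The cone is
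therefore $Q\cur\pi$ for a plane $\pi\supset Z$.

Put $\varepsilon_k^2:=h_*(0,Lr_k)$. Then $\varepsilon_k\to0$, and
$r_k/\varepsilon_k\to0$ by \eqref{eq:lower}. By \eqref{eq:planes}, after rotations
tending to the identity we may assume that $\pi$ realizes $h_*(0,Lr_k)$. Restrict
$T_k$ as in Step~3 of Proposition~\ref{prop:area}. Then $q=Q$, and
\eqref{eq:height} and \eqref{eq:excess} give
\[
 |y|\le C\varepsilon_k\ \text{ on }\spt T_k,\qquad E_k\le C\varepsilon_k^2.
\]

Let $\tilde v_k$ be given by (A2). The maps $\tilde v_k/\varepsilon_k$ have bounded
energy and are uniformly bounded on $\tilde G_k$. By the Poincar\'e inequality, a
subsequence converges in $L^2(D_2)$ to a $Q$-valued map $u$.

We may assume that $E_k/\varepsilon_k^2$ converges. If the limit is zero, $u$ is
constant. Otherwise $\Lambda r_kE_k^{-1/2}\to0$, and (A2) exhibits $u$ as a limit
of Dir-minimizers of bounded energy. In both cases $u$ is Dir-minimizing and
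continuous in $D_{3/2}$, by \cite[Proposition~3.20 and Theorem~0.9]{DSQ}. Moreover,
\begin{equation}\label{eq:conv}
 \int\Psi(\bp z,y/\varepsilon_k)\dd\|T_k\|\longrightarrow
 \int\sum_{i=1}^Q\Psi(\xi,u_i(\xi))\dd\xi
\end{equation}
for every continuous $\Psi$ that vanishes when $\xi$ is outside a compact subset
of $D_{3/2}$.

\medskip\noindent\emph{Step 4: all sheets of $u$ meet on $Z$.}
Let $\xi_0\in Z$, and choose $x_k\in\mathcal S$ with $x_k/r_k\to\xi_0$. Along a
subsequence, $y(x_k/r_k)/\varepsilon_k$ converges to a vector $y_0$. For
$0<s\le1/L$, \eqref{eq:conv} gives
\[
 \frac{h(x_k,sr_k,\pi)}{\varepsilon_k^2}\longrightarrow
 g(s):=s^{-n-2}\int\psi\Bigl(\frac{|\xi-\xi_0|^2}{s^2}\Bigr)\sum_i|u_i(\xi)-y_0|^2\dd\xi.
\]
Fix $s$, and use Proposition~\ref{prop:area} at $x_k$ for $r\in[sr_k,r_k/L]$. On
this range $a(x_k,r)\to0$ uniformly and $\cE\le C_s\varepsilon_k^2$. Since
$\Theta(x_k)=Q$, the formula for $\dot a$ and \eqref{eq:Hz} give $a(x_k,r)\ge-Cr^2$.
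Hence
\[
 \dot h=4a+2\av{H\cdot y}_\phi+e_1+2e_2
 \ge-C_s\bigl(r_k^2+r_k\varepsilon_k+\varepsilon_k^{2+2\beta}\bigr)=-o(\varepsilon_k^2).
\]
It follows that $g(s)\le g(1/L)$. Letting $s\downarrow0$ and using the continuity of
$u$, we get $u(\xi_0)=Q\cur{y_0}$. The choice $x_k=0$ gives $u(0)=Q\cur0$.

On a connected domain, a Dir-minimizer either is $Q$ copies of a harmonic function
or takes values of the form $Q\cur{y_0}$ only on a set of dimension at most $n-2$
\cite[Proposition~3.22]{DSQ}. Thus $u=Q\cur{u_0}$ with $u_0$ harmonic and
$u_0(0)=0$. Use the graph of $\varepsilon_kDu_0(0)$ as a competitor in the definition
of $h_*$. By \eqref{eq:lower} and \eqref{eq:conv},
\[
 (s/L)^{2\lambda}\le\limsup_{k\to\infty}\frac{h_*(0,sr_k)}{\varepsilon_k^2}\le Cs^2
 \qquad(0<s<1).
\]
This is impossible for small $s$.
\end{proof}

\section{The Weiss formula and rectifiability}\label{sec:weiss}

For $\mu$-almost every $z$, define the affine function
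\[
 \ell_z(x):=(z-x)\cdot\nabla t(z)-2t(z).
\]
It measures how far $t$ is from being homogeneous of degree two about $x$ along
the current.

We use two rectifiability criteria. First, suppose that $S$ is a Borel set with
$\cH^{n-1}(S)<\infty$. Put $\nu:=\cH^{n-1}\res S$ and
\[
 \beta_\nu(x,r)^2:=\inf_V\,r^{-n-1}\int_{B_r(x)}\dist(w,V)^2\dd\nu(w),
\]
where $V$ ranges over affine $(n-1)$-planes. By Azzam--Tolsa \cite{AT}, $S$ is
countably $(n-1)$-rectifiable if $\int_0^1\beta_\nu(x,r)^2\,\mathrm dr/r<\infty$ for
$\nu$-almost every $x$. Second, by De Lellis--Fleschler \cite[Theorem~1.1]{DF}, a
Borel set is countably $(n-1)$-rectifiable if all its closed subsets of finite
$\cH^{n-1}$ measure are.

\begin{proposition}\label{prop:fast}
At every fast point $x$,
\begin{equation}\label{eq:dini}
 \int_{B_{R/4}(x)}\frac{\ell_z(x)^2}{|z-x|^{n+4}}\dd\mu(z)<\infty.
\end{equation}
The set of fast points in $\cD\cap\cC_Q$ is countably $(n-1)$-rectifiable.
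\end{proposition}

\begin{proof}
In Steps~1--4, $x=0$ is a fast point, and constants may depend on it.

\medskip\noindent\emph{Step 1: the monotonicity formula.}
By \eqref{eq:planes}, optimal planes at comparable radii of order $r$ differ by
$O(r^\lambda)$ for every $\lambda<1$. They therefore converge to a plane $\pi$. For
this plane, \eqref{eq:height} gives
\begin{equation}\label{eq:fastdecay}
 \cE=O(r^{2\lambda}),\qquad|y|=O(|z|^{1+\lambda})\ \text{ on }\spt T,
 \qquad\text{for every }\lambda<1.
\end{equation}
Every tangent cone of $T$ at $0$ has support $\pi$. So $\pi$ lies in the tangent
half-space of $\oM$, and hence $\pi\subset T_0\Gamma$. Define
\begin{align*}
 W&:=r^{-2}(2a-h),\\
 J&:=r^{-2}(p-2b+h)=r^{-4}\av{|z^\perp+y|^2}_\psi,\\
 Y&:=r^{-2}(h-b)=r^{-4}\av{y\cdot(z^\perp+y)}_\psi,
\end{align*}
and $\hat h:=r^{-2}h$. By Cauchy--Schwarz, $Y^2\le\hat hJ$. The three identities in
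\eqref{eq:system} give
\begin{align*}
 \dot W&=2J+r^{-2}\bigl(2\av{H\cdot(z+y)}_\phi-e_1+2e_2\bigr),\\
 \dot{\hat h}&=-2Y+r^{-2}e_1,\\
 W+Y&=-r^{-2}\bigl(\av{H\cdot y}_\phi+e_2\bigr).
\end{align*}
By \eqref{eq:cancel} and \eqref{eq:fastdecay}, $H\cdot(z+y)=O(|z|^{2+\lambda})$.
With \eqref{eq:Hz}, this also gives $H\cdot y=O(|z|^2)$. Choose $\lambda$ such that
$\lambda(1+\beta)>1$, and use \eqref{eq:errors}. We obtain $\alpha\in(0,1)$ and $A>0$
such that, for small $r$,
\begin{equation}\label{eq:weiss}
 |\dot W-2J|\le A\alpha r^\alpha,\qquad
 |\dot{\hat h}+2Y|\le A\alpha r^\alpha,\qquad|W+Y|\le A.
\end{equation}
In particular, $W+Ar^\alpha$ is nondecreasing.

\medskip\noindent\emph{Step 2: the limit of $W$ is finite.}
Suppose that $W\to-\infty$ as $r\downarrow0$. For small $r$, both
\[
 w:=-W-Ar^\alpha-2A\qquad\text{and}\qquad u:=\hat h+Ar^\alpha
\]
are positive. By \eqref{eq:weiss}, $Y\ge w+A$ and
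\[
 -\dot w\ge2J\ge\frac{2Y^2}u\ge\frac{2Yw}u,\qquad 2w\le-\dot u\le2Y.
\]
Thus $w/u$ is nonincreasing in $r$, and $w\ge cu$ for small $r$, with $c>0$. It
follows that $-\dot u\ge2cu$, and so $u\ge c'r^{-2c}$. This contradicts
\eqref{eq:fastdecay} for $\lambda>1-c$.

Hence $W$ has a finite limit, and $J$ is integrable near zero with respect to
$\mathrm dr/r$. By Fubini's theorem,
\[
 \int_{B_{R/4}}\frac{|z^\perp+y|^2}{|z|^{n+4}}\dd\mu<\infty.
\]
Now
\[
 \ell_z(0)=\bigl(Dt\cdot(z+y)-2t\bigr)-Dt\cdot(z^\perp+y),
\]
and the first term is $O(|z|^{2+\lambda})$ by \eqref{eq:cancel}. This proves
\eqref{eq:dini}.

\medskip\noindent\emph{Step 3: nondegeneracy at every small scale.}
We first record a weak form of Caffarelli's barrier argument \cite{Caffarelli98},
valid at any point $0\in\cC'$. Let $f_0>0$, $r\le R/4$ and $z_0\in B_{r/2}$, and put
\[
 F:=t-\frac{f_0}{8n}|z-z_0|^2.
\]
Then
\begin{equation}\label{eq:barrier}
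 \mm(0,r)<\frac{f_0r^2}{128n}\quad\Longrightarrow\quad
 \int_{B_{r/2}(z_0)}F_+^2\Bigl(f-\frac{f_0}2\Bigr)\dd\mu\le0.
\end{equation}
Indeed, the hypothesis makes $F$ negative on
$\spt T\cap B_{r/2}(z_0)\setminus B_{r/4}(z_0)$. Test \eqref{eq:firstvar} with
$F_+^2DF$, cut off in that annulus. This gives
\[
 \int_{B_{r/2}(z_0)}F_+^2\Delta F\dd\mu=-2\int_{B_{r/2}(z_0)}F_+|\nabla F|^2\dd\mu\le0.
\]
Where $F>0$ we have $t>0$, so $\eta=0$ and $\Delta F\ge f-f_0/2$. This proves
\eqref{eq:barrier}.

Now let the fast point $0$ belong to $\cD$. We claim that
\begin{equation}\label{eq:nondeg}
 \liminf_{r\downarrow0}r^{-2}\mm(0,r)>0.
\end{equation}
Take $f_0:=\tr_\pi D^2t(0)$. Since $|f-f_0|\le C(|z|+|\nabla y|)$, we have
$\int_{B_r}|f-f_0|\dd\mu=o(r^n)$. If $f_0\le0$, then \eqref{eq:upper} and
\eqref{eq:average} give $\av t_\psi=o(r^2)$. Since $\theta$ in \eqref{eq:sup} is
arbitrary, this implies $\mm(0,r)=o(r^2)$, contrary to $0\in\cD$. Hence $f_0>0$.

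Fix $0<\delta<f_0/(128n)$. We show that, for sufficiently small $r$,
\begin{equation}\label{eq:propagate}
 \mm(0,r)\le\delta r^2\quad\Longrightarrow\quad\mm(0,r/2)\le\delta(r/2)^2.
\end{equation}
If this fails, choose $z_0\in\spt T\cap B_{r/2}$ with $t(z_0)>\delta r^2/4$. By
\eqref{eq:barrier},
\[
 \frac{f_0}2\int_{B_{r/2}(z_0)}F_+^2\dd\mu
 \le\delta^2r^4\int_{B_r}|f-f_0|\dd\mu=o(r^{n+4}).
\]
On the other hand, \eqref{eq:mean} on $B_{\theta r}(z_0)$ gives
\[
 \frac{\delta r^2}4\le C(\theta r)^{-n}\int_{B_{\theta r}(z_0)}F_+\dd\mu+C\theta^2r^2.
\]
For a small fixed $\theta=\theta(\delta)$, Cauchy--Schwarz yields
$\int_{B_{r/2}(z_0)}F_+^2\dd\mu\ge c(\delta)r^{n+4}$. The two bounds are incompatible
for small $r$, which proves \eqref{eq:propagate}.

If \eqref{eq:nondeg} failed, we could iterate \eqref{eq:propagate} from an
arbitrarily small radius. This would give $\limsup_{r\downarrow0}r^{-2}\mm(0,r)\le4\delta$
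for every small $\delta$, again contrary to $0\in\cD$.

\medskip\noindent\emph{Step 4: a lower bound for the gradient.}
By \eqref{eq:nondeg} and \eqref{eq:sup} with $\theta$ small,
$\int_{B_r}t\dd\mu\ge cr^{n+2}$ for small $r$. By \eqref{eq:upper}, $t\le Cr^2$ on
$\spt T\cap B_r$. After decreasing $c$, the set $B_r\cap\{t\ge cr^2\}$ therefore has
mass at least $2cr^n$.

By \eqref{eq:dini}, $|\ell_z(0)|\le cr^2$ outside a subset of $B_r$ of mass $o(r^n)$.
Since $r|\nabla t|\ge2t-|\ell_z(0)|$ in $B_r$, we conclude that
\begin{equation}\label{eq:gradient}
 \mu\bigl(\{z\in B_r(x):|\nabla t(z)|\ge c_xr\}\bigr)\ge c_xr^n\qquad(0<r<r_x)
\end{equation}
at every fast point $x\in\cD$, for suitable $c_x,r_x>0$.

\medskip\noindent\emph{Step 5: the square function.}
The fast points of $\cD\cap\cC_Q$ form a Borel set, since the defining conditions
can be tested on dyadic radii. By \eqref{eq:ahlfors} and \eqref{eq:dini}, the Borel
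function
\[
 \Psi(w):=\int_{B_{R/4}(w)}\Bigl(\frac{|(z-w)^\perp|^2}{|z-w|^{n+2}}
 +\frac{\ell_z(w)^2}{|z-w|^{n+4}}\Bigr)\dd\mu(z)
\]
is finite on this set. By \cite{DF}, it suffices to treat a closed subset of finite
$\cH^{n-1}$ measure. Such a subset has finite upper density almost everywhere. Up
to a null set, it is thus a countable union of Borel sets $S$ on which $\Psi$ is
bounded and for which $\nu:=\cH^{n-1}\res S$ satisfies $\nu(B_r(z))\le C_Sr^{n-1}$
for all $z$ and $r$. Fix one such $S$.

If $\nabla t(z)\ne0$, then $V_z:=\{w\in z+T_z:\ell_z(w)=0\}$ is an affine
$(n-1)$-plane, and
\[
 \dist(w,V_z)^2=|(z-w)^\perp|^2+\frac{\ell_z(w)^2}{|\nabla t(z)|^2}\qquad(w\in\R^m).
\]
Use $V_z$ in the definition of $\beta_\nu$ and average over the set in
\eqref{eq:gradient}. For $x\in S$ and $r<r_x$ this gives
$\beta_\nu(x,r)^2\le C_x\,\Xi(x,r)$, where
\[
 \Xi(x,r):=r^{-2n-1}\int_{B_r(x)}\int_{B_r(x)}
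 \Bigl(|(z-w)^\perp|^2+\frac{\ell_z(w)^2}{r^2}\Bigr)\dd\mu(z)\dd\nu(w).
\]
The growth bound for $\nu$ and Fubini's theorem give
\[
 \int\Xi(x,r)\dd\nu(x)\le C_S\,r^{-n-2}\int\!\!\int_{B_{2r}(w)}
 \Bigl(|(z-w)^\perp|^2+\frac{\ell_z(w)^2}{r^2}\Bigr)\dd\mu(z)\dd\nu(w).
\]
Integrating in $r$, we obtain
\[
 \int\!\!\int_0^{R/8}\Xi(x,r)\,\frac{\mathrm dr}r\dd\nu(x)\le CC_S\int\Psi\dd\nu<\infty.
\]
Hence $\int_0^1\beta_\nu(x,r)^2\,\mathrm dr/r<\infty$ for $\nu$-almost every $x$, and
$S$ is countably $(n-1)$-rectifiable by \cite{AT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Countably many balls $B_{R/2}(x_0)$ as above cover $\cC$. In each of them,
Proposition~\ref{prop:detach} gives the bound on $\mathbf d$ and the $C^{1,1}$
regularity; away from $\cC$, the regular set is smooth. By \eqref{eq:strata} and
Proposition~\ref{prop:slow}, the points of $\cC'$ that are not fast form an
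$\cH^{n-1}$-null set. The fast points of $\cD\cap\cC'$ form a countably
$(n-1)$-rectifiable set by Proposition~\ref{prop:fast}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $\Gamma$ we have $\Hess t=\Hess\rho+2\kappa\,\mathrm d\rho\otimes\mathrm d\rho$. By
the choice of $\kappa$, the $n$ smallest eigenvalues of $\Hess t$ are eigenvalues of
$\Hess\rho|_{T\Gamma}$. Their sum is positive by \eqref{eq:concave}. Taking $B$ small,
we thus have $f\ge f_0$ almost everywhere in $B$, for a constant $f_0>0$.

Let $x\in\cF\cap\cC'$ and $r\le R/4$. There is $z_0\in\spt T\cap B_{r/2}(x)$ with
$t(z_0)>0$, and for this $z_0$ the integral in \eqref{eq:barrier} is positive.
Therefore $\mm(x,r)\ge f_0r^2/(128n)$. Hence $\cF\subset\cD$, and $\cF$ is countably
$(n-1)$-rectifiable by Theorem~\ref{thm:general}.

Near a point of $\spt T\setminus\cF$, the current is supported in one of the smooth
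manifolds without boundary $\oM\setminus\Gamma$ and $\Gamma$, and it minimizes area
there. By Almgren's theorem \cite{Almgren,DS3}, it is an integer multiple of a smooth
submanifold outside a set of dimension at most $n-2$. If the manifold is $\Gamma$ and
$\dim\Gamma=n$, the constancy theorem gives this conclusion directly. Thus
$\cH^{n-1}(\Sing(T)\setminus\cF)=0$.

Finally, $\Reg(T)$ is locally $C^{1,1}$ by Theorem~\ref{thm:general}. Outside $\cF$ it
is locally a minimal submanifold of a smooth manifold, and so it is smooth.
\end{proof}

\section{Sharpness of the dimension bound and of the curvature condition}\label{sec:sharp}

Both examples have two sheets. One stays on the obstacle and the other leaves it.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{Step 1: a singular set of dimension $n-1$.}
Write points of $\R^m$ as $(\xi,w)\in\R^{m-n+1}\times\R^{n-1}$, and let
$K:=\{|\xi|\le1\}$. Exactly $n-1$ principal curvatures of $\partial K$ vanish and the
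others equal one, so \eqref{eq:concave} holds. Consider the unit-speed curves
\[
 \gamma_1(s):=e_1\cos s+e_2\sin s,\qquad
 \gamma_2(s):=\begin{cases}\gamma_1(s),&s\le0,\\ e_1+se_2,&s\ge0,\end{cases}
 \qquad|s|\le1.
\]
Let $T_i$ be the restriction of $\cur{\gamma_i}\times\cur{\R^{n-1}}$ to
$U:=B_{1/2}((e_1,0))$.

Let $\vartheta(\xi)$ be the angle between $\xi$ and $\gamma_1(-1)$. Define
$u:=\vartheta$ for $|\xi|\le1$, and
\[
 u(\xi):=\vartheta(\xi)+\sqrt{|\xi|^2-1}-\arccos\frac1{|\xi|}\qquad(|\xi|\ge1).
\]
Then $u\in C^1(U)$, and on $U\cap\oM$,
\[
 |Du|^2=\frac1{|\xi|^2}+\frac{|\xi|^2-1}{|\xi|^2}=1.
\]
Moreover, $u(\gamma_i(s))=1+s$. The continuous form
$\mathrm du\wedge\mathrm dw_1\wedge\dots\wedge\mathrm dw_{n-1}$ thus has comass one on
$U\cap\oM$ and calibrates $T_1$ and $T_2$. Mollifying $u$ shows that it vanishes on
boundaries of integral currents with compact support in $U$.

Hence $T_2$ and $T_1+T_2$ are constrained minimizers. The first has no singular points
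and is not $C^2$. For the second,
$\Sing(T_1+T_2)=\cF=U\cap\{\xi=e_1\}$. This proves (i).

\medskip\noindent\emph{Step 2: a convex obstacle with flat channels.}
Let $P\subset[-\frac12,\frac12]$ be a Cantor set of positive length, with bounded
complementary intervals $I_j$. Let $I_j'$ be the open middle ninth of $I_j$. Choose
$\theta_j\in C_c^\infty(I_j;[0,1])$ equal to one on the middle third of $I_j$.

Let $g$ be a smooth convex function on $\R$ such that $g''$ vanishes exactly on the
closure of $\bigcup_jI_j'$. Since $g''>0$ on $\spt\theta_j''$, we can choose
$\epsilon_j>0$ so small that
\[
 \bar u:=-g+\sum_j\epsilon_j\theta_j
\]
is smooth and concave. Regard $g$ and $\bar u$ as functions of $x_1$. Let $D$ be the
unit ball of $\R^n$, and set
\[
 K:=\{x\in\R^m:x_{n+1}\le-g(x_1)\},\qquad U:=D\times\R^{m-n}.
\]
The obstacle $K$ is smooth and convex.

For large $k$, let $u$ minimize $\int_D\sqrt{1+|Du|^2}$ among the $k$-Lipschitz
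functions with $u\ge-g$ in $D$ and $u=\bar u$ on $\partial D$. Comparison with the
tangent planes of $\bar u$ gives $u\le\bar u$. The smooth boundary data satisfy the
bounded slope condition on $\partial D$, which provides affine lower barriers.
Comparing $u$ with its translates now bounds $\Lip u$ independently of $k$. By
convexity, for large $k$ the function $u$ therefore minimizes area among all Lipschitz
functions with the same obstacle and boundary values.

Since $-g\le u\le\bar u$, we have $u=-g$ on $D\cap\{x_1\in P\}$. On the connected set
$D\cap\{x_1\in I_j'\}$ the function $g$ is affine. So $u+g$ is there a nonnegative
supersolution of a uniformly elliptic equation in divergence form. It equals
$\epsilon_j$ on $\partial D\cap\{x_1\in I_j'\}$. By the strong maximum principle,
\begin{equation}\label{eq:channels}
 u>-g\qquad\text{in }D\cap\{x_1\in I_j'\}.
\end{equation}

\medskip\noindent\emph{Step 3: the two-sheeted minimizer.}
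Let $T$ be the sum of the upward oriented graphs of $-g$ and $u$ in
$\R^{n+1}\times\{0\}$. Projection onto this subspace fixes $T$ and maps $U\cap\oM$
into itself. To prove minimality we may thus assume that $m=n+1$.

Let $E_1\subset E_2$ be the two subgraphs in $U$. Each $E_i$ minimizes perimeter among
its compact perturbations that contain $K\cap U$. Indeed, vertical rearrangement
\cite[Lemma~14.7]{Giusti} reduces this claim to subgraphs of $BV$ functions $v\ge-g$.
Mollifying $v+g$, and using a cutoff near $\partial D$, reduces it further to
Lipschitz functions. For these it follows from the minimality of $u$ and from the
concavity of $-g$.

A competitor for $T$ is the boundary of an integer-valued $BV$ function
\[
 \Theta':=\mathbf 1_{E_1}+\mathbf 1_{E_2}+\varsigma,
\]
where $\varsigma$ has compact support in $W\cap\oM$ and $W\Subset U$. The sets
$\{\Theta'\ge2\}$ and $\{\Theta'\ge1\}$ are admissible perturbations of $E_1$ and
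$E_2$, respectively. By the coarea formula,
\begin{align*}
 |D\Theta'|(W)&\ge\operatorname{Per}(\{\Theta'\ge2\};W)+\operatorname{Per}(\{\Theta'\ge1\};W)\\
 &\ge\operatorname{Per}(E_1;W)+\operatorname{Per}(E_2;W)=\|T\|(W).
\end{align*}
Thus $T$ is a constrained minimizer.

The intervals $I_j'$ accumulate at every point of $P$. By \eqref{eq:channels}, each
point of the graph of $-g$ over $D\cap\{x_1\in P\}$ therefore lies in $\cF$. Every
neighborhood of such a point contains a piece of this smooth graph and also points
of $\spt T$ outside the graph. So the point is singular. These points form a set of
positive $\cH^n$ measure, which proves (ii).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Allard} W.~K. Allard, On the first variation of a varifold,
\emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{Almgren} F.~J. Almgren, Jr., \emph{Almgren's Big Regularity Paper},
World Scientific, 2000.

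\bibitem{AT} J.~Azzam and X.~Tolsa, Characterization of $n$-rectifiability in terms
of Jones' square function: Part II, \emph{Geom. Funct. Anal.} 25 (2015), 1371--1412.

\bibitem{BarozziMassari} E.~Barozzi and U.~Massari, Regularity of minimal boundaries
with obstacles, \emph{Rend. Sem. Mat. Univ. Padova} 66 (1982), 129--135.

\bibitem{Bombieri} E.~Bombieri, Regularity theory for almost minimal currents,
\emph{Arch. Rational Mech. Anal.} 78 (1982), 99--130.

\bibitem{BrezisKinderlehrer} H.~Brezis and D.~Kinderlehrer, The smoothness of solutions
to nonlinear variational inequalities, \emph{Indiana Univ. Math. J.} 23 (1974), 831--844.

\bibitem{Caffarelli77} L.~A. Caffarelli, The regularity of free boundaries in higher
dimensions, \emph{Acta Math.} 139 (1977), 155--184.

\bibitem{Caffarelli98} L.~A. Caffarelli, The obstacle problem revisited,
\emph{J. Fourier Anal. Appl.} 4 (1998), 383--402.

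\bibitem{DF} C.~De Lellis and I.~Fleschler, An elementary rectifiability lemma and some
applications, arXiv:2307.02866.

\bibitem{DSk} C.~De Lellis and A.~Skorobogatova, The fine structure of the singular set
of area-minimizing integral currents I: the singularity degree of flat singular points,
arXiv:2304.11552.

\bibitem{DSQ} C.~De Lellis and E.~Spadaro, $Q$-valued functions revisited,
\emph{Mem. Amer. Math. Soc.} 211 (2011), no.~991.

\bibitem{DS3} C.~De Lellis and E.~Spadaro, Regularity of area minimizing currents III:
blow-up, \emph{Ann. of Math.} 183 (2016), 577--617.

\bibitem{DSS} C.~De Lellis, E.~Spadaro and L.~Spolaor, Regularity theory for
$2$-dimensional almost minimal currents I: Lipschitz approximation,
\emph{Trans. Amer. Math. Soc.} 370 (2018), 1783--1801. Numbering as in arXiv:1508.05507.

\bibitem{Federer} H.~Federer, Curvature measures,
\emph{Trans. Amer. Math. Soc.} 93 (1959), 418--491.

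\bibitem{FGKS} A.~Figalli, A.~Guerra, S.~Kim and H.~Shahgholian, Constraint maps:
insights and related themes, \emph{La Matematica} 5 (2026), Article 26.

\bibitem{FKS} A.~Figalli, S.~Kim and H.~Shahgholian, Constraint maps with free
boundaries: the obstacle case, \emph{Arch. Ration. Mech. Anal.} 248 (2024), Paper No.~79.

\bibitem{FGS} M.~Focardi, F.~Geraci and E.~Spadaro, The classical obstacle problem for
nonlinear variational energies, \emph{Nonlinear Anal.} 154 (2017), 71--87.

\bibitem{Giusti} E.~Giusti, \emph{Minimal Surfaces and Functions of Bounded Variation},
Birkh\"auser, 1984.

\bibitem{GS} M.~Goering and A.~Skorobogatova, Flat interior singularities for area
almost-minimizing currents, arXiv:2309.09634.

\bibitem{HardtSimon} R.~Hardt and L.~Simon, Boundary regularity and embedded solutions
for the oriented Plateau problem, \emph{Ann. of Math.} 110 (1979), 439--486.

\bibitem{Hildebrandt} S.~Hildebrandt, On the regularity of solutions of two-dimensional
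variational problems with obstructions, \emph{Comm. Pure Appl. Math.} 25 (1972), 479--496.

\bibitem{KMW} B.~Krummel, P.~Minter and N.~Wickramasekera, A branch set stratification
for stationary varifolds with epsilon-regularity, arXiv:2606.01511.

\bibitem{KW1} B.~Krummel and N.~Wickramasekera, Analysis of singularities of
area-minimizing currents, Part I, arXiv:2304.10653.

\bibitem{KW3} B.~Krummel and N.~Wickramasekera, Analysis of singularities of
area-minimizing currents, Part III: branch points of planar frequency $\ne2$, higher
order asymptotics, and the local topology, arXiv:2607.13356.

\bibitem{Lin} F.-H. Lin, \emph{Regularity for a Class of Parametric Obstacle Problems},
Ph.D. thesis, University of Minnesota, 1985.

\bibitem{Liu} Y.~Liu, The sharp $C^{1,1}$ target threshold for minimizing constraint
maps, arXiv:2609.08952.

\bibitem{Luckhaus} S.~Luckhaus, Partial H\"older continuity for minima of certain
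energies among maps into a Riemannian manifold, \emph{Indiana Univ. Math. J.} 37 (1988),
349--367.

\bibitem{Miranda} M.~Miranda, Frontiere minimali con ostacoli,
\emph{Ann. Univ. Ferrara} 16 (1971), 29--37.

\bibitem{NV} A.~Naber and D.~Valtorta, Rectifiable-Reifenberg and the regularity of
stationary and minimizing harmonic maps, \emph{Ann. of Math.} 185 (2017), 131--227.

\bibitem{OpenAI} OpenAI, A codimension-one bound for the singular set of a stationary
integral varifold, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Simon} L.~Simon, \emph{Lectures on Geometric Measure Theory},
Australian National University, 1983.

\bibitem{Spolaor} L.~Spolaor, Almgren's type regularity for semicalibrated currents,
\emph{Adv. Math.} 350 (2019), 747--815.

\bibitem{SWZ} P.~Sternberg, G.~Williams and W.~P. Ziemer, $C^{1,1}$-regularity of
constrained area minimizing hypersurfaces, \emph{J. Differential Equations} 94 (1991),
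83--94.

\bibitem{Tomi} F.~Tomi, Minimal surfaces and surfaces of prescribed mean curvature
spanned over obstacles, \emph{Math. Ann.} 190 (1971), 248--264.

\bibitem{Weiss} G.~S. Weiss, A homogeneity improvement approach to the obstacle problem,
\emph{Invent. Math.} 138 (1999), 23--50.

\bibitem{White} B.~White, Stratification of minimal surfaces, mean curvature flows, and
harmonic maps, \emph{J. Reine Angew. Math.} 488 (1997), 1--35.

\end{thebibliography}

\end{document}
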